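\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{S^{n-1}}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\vbar}{\overline V}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\intt}{int}
\allowdisplaybreaks[2]

\title{Sharp stability of the centered logarithmic\\ Brunn--Minkowski inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
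Stability of the logarithmic Brunn--Minkowski and logarithmic Minkowski inequalities is proved for all convex bodies in $\R^n$ with centroid at the origin. A pair with deficit $\delta$ lies within relative volume distance $n^c\delta^{1/4}$ of an equality case, where $c$ is an absolute constant. The exponent $1/4$ is optimal for every $n\ge2$, and for $n\ge3$ it is optimal even among origin-symmetric bodies. It improves to $1/2$ when one body stays away from direct sums. An estimate by inclusions, with exponent $1/(2n+2)$, is also obtained.
\end{abstract}

\section{Introduction}

Throughout, $n\ge2$. For a convex body $K\subset\R^n$, let $|K|$, $h_K$ and $g(K)$ be its volume, support function and centroid. The body is \emph{centered} when $g(K)=0$. In that case $d\vbar_K=h_K\,dS_K/(n|K|)$ is its cone-volume probability measure, $S_K$ being the surface area measure. A positive $h\in C(\Sn)$ determines the Wulff body
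\[
 W[h]=\{x\in\R^n: x\cdot\theta\le h(\theta)\text{ for all }\theta\in\Sn\}.
\]
The logarithmic Brunn--Minkowski and logarithmic Minkowski deficits of two centered bodies are
\begin{align*}
 \delta_t(K,L)&=\frac1{t(1-t)}\log\frac{|W[h_K^{1-t}h_L^t]|}{|K|^{1-t}|L|^t}\qquad(0<t<1),\\
 \delta_0(K,L)&=\lim_{t\downarrow0}\delta_t(K,L)=n\int_{\Sn}\log\frac{h_L}{h_K}\,d\vbar_K-\log\frac{|L|}{|K|}.
\end{align*}
Call a pair $(K',L')$ \emph{extremal} if
\[
 K'=K_1\oplus\cdots\oplus K_r,\qquad L'=a_1K_1\oplus\cdots\oplus a_rK_r,
\]
where $r\ge1$, $a_i>0$, and the $K_i$ are centered convex bodies in nonzero complementary subspaces. Liu, Sun and Xiong \cite{LSX} proved that the deficits are nonnegative and vanish exactly on extremal pairs. We measure the distance from these pairs by
\[
 \alpha(K,L)=\inf\left\{\frac{|K\triangle K'|}{|K|}+\frac{|L\triangle L'|}{|L|}:\ (K',L')\text{ extremal}\right\}.
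\]

The main result bounds this distance by the deficit.

\begin{theorem}\label{thm:main}
There is an absolute constant $c$ such that, for all centered convex bodies $K,L\subset\R^n$ and all $t\in[0,1)$,
\begin{equation}\label{eq:main}
 \alpha(K,L)\le n^c\,\delta_t(K,L)^{1/4}.
\end{equation}
\end{theorem}

For $0<t<1$ this reads
\[
 \big|W[h_K^{1-t}h_L^t]\big|\ge |K|^{1-t}|L|^t\exp\big(n^{-4c}\,t(1-t)\,\alpha(K,L)^4\big).
\]
The projections onto the summands of $K'$ map $K'$ into itself, so they stay bounded along convergent sequences. Hence $\alpha$ vanishes only on extremal pairs, and \eqref{eq:main} contains both inequalities with their equality cases. It also quantifies uniqueness in the centered logarithmic Minkowski problem. Indeed, $\delta_0(K,L)+\delta_0(L,K)=n\int\log(h_L/h_K)\,d(\vbar_K-\vbar_L)$. If $rB\subset K,L\subset RB$, with $B$ the Euclidean unit ball, the integrand is $(2R/r)$-Lipschitz. In terms of the Wasserstein distance $W_1$, therefore,
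\[
 \alpha(K,L)\le n^c\big(2n(R/r)\,W_1(\vbar_K,\vbar_L)\big)^{1/4}.
\]

Neither the exponent nor the dependence on $t$ in \eqref{eq:main} can be improved.

\begin{theorem}\label{thm:sharp}
For every $n\ge2$ there are $c_n>0$ and centered polytopes $K_\theta,L_\theta\subset\R^n$, origin-symmetric if $n\ge3$, such that for all sufficiently small $\theta>0$ and all $t\in[0,1)$,
\[
 \alpha(K_\theta,L_\theta)\ge c_n\theta,\qquad \delta_t(K_\theta,L_\theta)\le\theta^4/c_n.
\]
\end{theorem}

In these examples $K_\theta$ is at distance about $\theta$ from a direct sum, and also at distance about $\theta$ from a dilate of $L_\theta$. The deficit is of the order of the product of the two squared distances. A quadratic estimate is restored when the first distance is bounded below. Put $\iota(K)=\inf|K\triangle K'|/|K|$, the infimum being over centered direct sums $K'$ with at least two summands. This number is positive unless $K$ is such a sum.

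\begin{theorem}\label{thm:quadratic}
There is an absolute constant $c$ such that, for all centered convex bodies $K,L\subset\R^n$ of equal volume and all $t\in[0,1)$,
\[
 \iota(K)^2\,\frac{|K\triangle L|}{|K|}\le n^c\,\delta_t(K,L)^{1/2}.
\]
\end{theorem}

The last result expresses closeness by inclusions.

\begin{theorem}\label{thm:inclusion}
There is an absolute constant $c$ with the following property. If $K,L\subset\R^n$ are centered convex bodies and $\delta_t(K,L)\le\eps$ for some $t\in[0,1)$ and $\eps>0$, then some extremal pair $(K',L')$ satisfies
\[
 K'\subset K\subset\big(1+n^c\eps^{1/(2n+2)}\big)K',\qquad
 L'\subset L\subset\big(1+n^c\eps^{1/(2n+2)}\big)L'.
\]
\end{theorem}

Boxes with truncated corners show that the exponent in Theorem~\ref{thm:inclusion} cannot exceed $1/n$ \cite{BD}. Its order is thus correct, but its best value is not determined here. No attempt is made to optimize $c$.

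The logarithmic inequalities were conjectured for origin-symmetric bodies, and proved in the plane, by B\"or\"oczky, Lutwak, Yang and Zhang \cite{BLYZ}. The symmetric inequality in all dimensions is the subject of the preprint \cite{OAI}, and the centered case with its equality conditions is that of \cite{LSX}.

The closest earlier stability theorem is due to B\"or\"oczky and De \cite{BD}. They assume that $K$ and $L$ are invariant under the same $n$ independent linear reflections, the setting of \cite{BK}, and obtain the inclusions of Theorem~\ref{thm:inclusion} with error $c^n\eps^{1/(95n)}$. Theorem~\ref{thm:inclusion} removes the symmetry assumption and improves both the exponent and the constant. When one body is a ball, Ivaki obtained the exponent $1/(n+1)$; see the discussion in \cite{BD}. For results near the ball see \cite{CLM,DGL}, for the $L_p$ inequality with $p>1$ see \cite{BMR}, and for the related Gaussian (B)-theorem see \cite{Pu}. The counterpart of Theorem~\ref{thm:main} for the classical Brunn--Minkowski inequality is the theorem of Figalli, Maggi and Pratelli \cite{FMP}, in which the constant is polynomial and the optimal exponent is $1/2$.

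We take from \cite{LSX} the volume functional optimized over exponential weights, and the idea that a matrix field with small derivative in moment coordinates detects a splitting. The tensor calculation behind Lemma~\ref{lem:second} is that of \cite{OAI}, with the remainder retained as in \cite{LSX}. Here it is carried out directly on a simple polytope, using the toric K\"ahler--Ricci soliton \cite{WZ,SZ,Le}, so that every field has boundary values.

Two further steps replace the compactness argument of \cite{LSX}. First, uniform Hessian bounds give a trace estimate: when the second variation is small, the facet normals are, on average, approximate eigenvectors of one matrix. The bounds are proved by the maximum principle methods of Klartag \cite{Kl} and Pogorelov \cite[Section 17.6]{GT}. Second, this information is transferred from one intermediate body to $K$ and $L$. The matrix may be arbitrarily large, so errors cannot simply be transported by its exponential. We control them by an entropy argument along a flag of subspaces, which is a quantitative relative of the section--projection inequality of Spingarn and of Milman and Pajor \cite{Sp,MP}. Eigenvalues are grouped according to their gaps, as in \cite{BD}.

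Section~\ref{sec:pre} fixes notation and proves two elementary lemmas. Section~\ref{sec:main} proves Theorem~\ref{thm:main}. The examples are constructed in Section~\ref{sec:sharp}, and Section~\ref{sec:rest} proves Theorems~\ref{thm:quadratic} and~\ref{thm:inclusion}.

\section{Preliminaries}\label{sec:pre}

Except in Section~\ref{sec:sharp}, $X\lesssim Y$ means $X\le n^cY$ with an absolute constant $c$, and $X=O(Y)$ means $|X|\lesssim Y$. A number is \emph{small} if it is at most $n^{-c}$ for a sufficiently large absolute $c$. A body is \emph{round} if it lies between $n^{-c}B$ and $n^cB$ for an absolute $c$. For a symmetric matrix $M$, write $M(a,b)=a\cdot Mb$.

A centered body $K$ satisfies $-K\subset nK$. If $\Sigma_K$ is the covariance matrix of its uniform measure, then by \cite{KLS}
\begin{equation}\label{eq:kls}
 \Sigma_K^{1/2}B\subset K\subset(n+1)\Sigma_K^{1/2}B.
\end{equation}
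A log-concave probability measure supported in $RB$ has Poincar\'e constant at most an absolute multiple of $R^2$ \cite{Bo}.

For a convex body $C$ with $0\in\intt C$, put
\[
 \cP(C)=\min_{\xi\in\R^n}\log\int_Ce^{-\xi\cdot x}\,dx.
\]
By \cite[Lemma 2.3]{LSX}, the minimizer $\xi=\xi_C$ is unique, and it is the only $\xi$ for which the weight has centroid zero. The functional $\cP$ is continuous and increasing, and $\cP(C)\le\log|C|$, with equality for centered $C$. Clearly $\cP(SC)=\cP(C)+\log|\det S|$ for $S\in\mathrm{GL}(n)$, and $\cP$ is additive on orthogonal direct sums. With $\nu$ the outer unit normal and $dy$ the surface measure on $\partial C$, define
\[
 d\mu=e^{-\xi\cdot x-\cP(C)}\,dx\ \text{ on }C,\qquad
 d\sigma=h_C(\nu)e^{-\xi\cdot y-\cP(C)}\,dy,\qquad p=p(y)=\frac{\nu}{h_C(\nu)}.
\]
Thus $h_C(p)=p\cdot y=1$. Write $\E$ for integration against $\mu$, and $\diver_\mu X=\diver X-\xi\cdot X$. The divergence theorem becomes
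\begin{equation}\label{eq:div}
 \E\diver_\mu X=\int p\cdot X\,d\sigma.
\end{equation}

The functional $\cH(a)=\cP(W[e^a])$ on $C(\Sn)$ has derivative $f\mapsto\int f(\nu)\,d\sigma$ at $\log h_C$, and it is concave \cite[Lemma 2.4 and Section 3.2]{LSX}. Hence every convex body $D$ with $0\in\intt D$ satisfies
\begin{equation}\label{eq:tangent}
 \cP(D)\le\cP(C)+\int\log h_D(p)\,d\sigma.
\end{equation}
Concavity is derived again after Lemma~\ref{lem:second}, so the limiting arguments of \cite[Section 3]{LSX} are not needed.

\begin{lemma}\label{lem:basic}
Suppose $B\subset C\subset RB$. Then $\sigma(\partial C)=n$, $|\xi|\le n$ and $\int y\otimes p\,d\sigma=I$. For every vector $\zeta$ and every matrix $S$,
\begin{equation}\label{eq:span}
 |\zeta|\le\int|y\cdot\zeta|\,d\sigma,\qquad
 |\zeta|\le R\int|p\cdot\zeta|\,d\sigma,\qquad
 \|S\|\le R\int|Sp|\,d\sigma.
\end{equation}
Put $\kappa=1/(4nR)$. In the coordinates $x=ry$, $y\in\partial C$, the measures $d\mu$ and $dr\,d\sigma$ agree up to absolute factors for $1-2\kappa\le r\le1$.
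\end{lemma}

\begin{proof}
For $a\in C$, formula \eqref{eq:div} with $X=x-a$ gives $n+\xi\cdot a=\int(1-p\cdot a)\,d\sigma\ge0$. This proves the first two claims. Linear fields $X$ give the third. The identity $|\zeta|^2=\int(y\cdot\zeta)(p\cdot\zeta)\,d\sigma$, with $|p|\le1$ and $|y|\le R$, gives the first two bounds in \eqref{eq:span}. For the last take $\zeta=S^Te$ with $|e|=1$. Finally, $d\mu=r^{n-1}e^{(1-r)\xi\cdot y}\,dr\,d\sigma$.
\end{proof}

\begin{lemma}\label{lem:fill}
Let $K\subset D$ be convex bodies with $K$ centered. If $\cP(D)\le\log|K|+\eta$ and $\eta>0$ is small, then
\[
 |D\setminus K|\le6\eta|K|,\qquad D\subset(1+O(\eta^{1/n}))K,\qquad
 |K\triangle(D-g(D))|\lesssim\eta|K|.
\]
\end{lemma}

\begin{proof}
We may assume $\Sigma_K=I$. For $\xi=\xi_D$ the hypothesis gives
\[
 \int_{D\setminus K}e^{-\xi\cdot x}\,dx+\int_K(e^{-\xi\cdot x}-1+\xi\cdot x)\,dx\le2\eta|K|.
\]
The second integral is a nonnegative convex function of $\xi$ that vanishes at zero. By \eqref{eq:kls} it is at least $|\xi|^2|K|/3$ when $|\xi|\le1/(n+1)$. Hence $|\xi|^2\le6\eta$. So $|\xi\cdot x|\le1$ on $D'=D\cap2(n+1)^3B$, and $|D'\setminus K|\le6\eta|K|$.

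Let $x\in D'$ lie on the boundary of $(1+m)K$, where $m>0$. Choose $q$ with $h_K(q)=1$ and $q\cdot x=1+m$, and put $s=m/(m+n+1)$. The body $(1-s)x+sK$ lies in $D'\cap\{w:q\cdot w\ge1\}$, so $s^n\le6\eta\le1/e$. This gives first $m\le n(n+1)$, and then $m\le(n+1)^2(6\eta)^{1/n}$. In particular $D'\subset(n+1)^3B$, so $D'=D$. It also follows that $|g(D)|\lesssim\eta$, which gives the last claim because $B\subset K$.
\end{proof}

\section{Proof of Theorem 1.1}\label{sec:main}

In the first three subsections,
\[
 C=\{x:\ell_i(x):=1-p_i\cdot x\ge0\text{ for all }i\}
\]
is a simple polytope with facets $F_i=C\cap\{\ell_i=0\}$. Numbers $\gamma_i$ are regarded as a function $\gamma$ on $\partial C$ that is constant on facets. Near a simple polytope, $\cP$ is a smooth function of the normals and the support numbers. Set
\[
 Q(\gamma)=-\frac{d^2}{ds^2}\Big|_{s=0}\cP\big(\{x:p_i\cdot x\le e^{s\gamma_i}\text{ for all }i\}\big).
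\]

\subsection{Moment coordinates on a simple polytope}

Assume for now that the $p_i$ are rational. We use the existence of toric K\"ahler--Ricci solitons \cite{WZ,SZ}, in the form given in \cite[Theorem 1.6 and Section 2]{Le}; our $u$ is twice the symplectic potential there. There is a function $u\in\sum_i\ell_i\log\ell_i+C^\infty(C)$, with $M=D^2u\succ0$ on $\intt C$, such that
\begin{equation}\label{eq:MA}
 \log\det M=x\cdot\nabla u-u-\xi\cdot x+\text{const}.
\end{equation}
The matrix $\tau=M^{-1}$ is smooth up to the boundary, and
\begin{equation}\label{eq:bdry}
 \tau p_i=\ell_iY_i\quad\text{with }Y_i\text{ smooth on }C,\qquad p_i\cdot Y_i=1\text{ on }F_i.
\end{equation}
Differentiating \eqref{eq:MA} gives $\diver_\mu\tau=-x$, row by row. Together with \eqref{eq:bdry}, this identity identifies the vector $\xi$ in \eqref{eq:MA} as $\xi_C$. Put
\[
 \Delta f=\diver_\mu(\tau\nabla f)=\tr(\tau D^2f)-x\cdot\nabla f.
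\]
The space $C^\infty(C)$ is the space of smooth torus-invariant functions on a compact orbifold, on which $\Delta$ is a weighted Laplacian. Two consequences will be used. First, $\Delta f\le0$ at a maximum point of $f$, even one on $\partial C$. Second, the range of $\Delta(\Delta+1)$ on $C^\infty(C)$ consists of the functions that are $L^2(\mu)$-orthogonal to its kernel.

Normalize $u(0)=0$ and $\nabla u(0)=0$. Let $z=\nabla u(x)\in\R^n$, and let $\varphi(z)=x\cdot z-u(x)$ be the Legendre transform. Then $x=\nabla\varphi$ and $\tau=D^2\varphi$, and by \eqref{eq:MA} the law of $z$ under $\mu$ is proportional to $e^{-\varphi}\,dz$. Repeated coordinate indices are summed. We have
\begin{equation}\label{eq:zform}
 \partial_{z_k}=\tau_{km}\partial_{x_m},\qquad
 \diver_\mu(\tau X)=(\partial_{z_k}-x_k)X_k,\qquad
 \Delta=M_{kl}\partial_{z_k}\partial_{z_l}-\xi_k\partial_{z_k}.
\end{equation}
Differentiating $\Delta x_j=-x_j$ in $z_k$ yields
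\begin{equation}\label{eq:Dtau}
 \Delta\tau_{jk}=-\tau_{jk}+M_{ab}M_{lm}\varphi_{jal}\varphi_{kbm}.
\end{equation}

\begin{lemma}\label{lem:hessian}
Suppose $B\subset C\subset RB$ with $R\lesssim1$, and put $d=\min_i\ell_i$. On $\intt C$,
\[
 \tau(q,q)\le1-q\cdot x\ \text{ whenever }h_C(q)\le1,\qquad
 |\nabla u|\lesssim\log\frac2d,\qquad
 \|M\|\lesssim\frac1d\log^3\frac2d.
\]
In particular, $\|\tau\|\lesssim1$.
\end{lemma}

\begin{proof}
For the first bound we may assume $q\ne0$ and $h_C(q)<1$. Put $\ell=1-q\cdot x$. By \eqref{eq:Dtau} and Cauchy--Schwarz, $\Delta\log\tau(q,q)\ge-1$ wherever $\tau(q,q)>0$. At a maximum point of $\tau(q,q)/\ell$ on $C$, therefore,
\[
 0\ge-1-\Delta\log\ell=-\frac1\ell+\frac{\tau(q,q)}{\ell^2}.
\]
So the maximum is at most one.

For the second bound, note that $u,\varphi\ge0$ and $\varphi(0)=0$. Integration by parts in $z$ gives $\E u\le\E[x\cdot z]=n$. Since $\varphi(\zeta)\ge(x\cdot\zeta)_+-u(x)$ and $\E x=0$, Lemma~\ref{lem:basic} implies
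\[
 |\zeta|\lesssim\E(x\cdot\zeta)_+\le\varphi(\zeta)+n\qquad(\zeta\in\R^n).
\]
Also $\varphi(2\zeta)\ge2\varphi(\zeta)$, so $\E e^{\varphi(z)/2}\le2^n$. Fix $x$ with $z\ne0$, and write $d=d(x)$. The ball of radius $d/4$ about $x+dz/(2|z|)$ lies in $C$ and has $\mu$-measure at least $e^{-2nR}(d/4R)^n$. It thus contains a point $x'$ with $\varphi(z')\lesssim\log(2/d)$. The monotonicity relation $(z'-z)\cdot(x'-x)\ge0$ gives $|z|\le3|z'|\lesssim\log(2/d)$.

The third bound is a Pogorelov estimate. Fix $x_0$, put $d_0=d(x_0)$, and set
\[
 w(x)=u(x)-u(x_0)-\nabla u(x_0)\cdot(x-x_0)-d_0/8.
\]
The first bound gives $M\succeq p_i\otimes p_i/\ell_i$, so $u-\ell_i\log\ell_i$ is convex. Hence
\[
 w+d_0/8\ge\ell_i\log(\ell_i/\ell_i(x_0))-\ell_i+\ell_i(x_0),
\]
and the right side exceeds $d_0/8$ when $\ell_i\le\ell_i(x_0)/2$. Thus $d\ge d_0/2$ on $\{w\le0\}$. On this set $|\nabla w|\le b$, for some $1\le b\lesssim\log(2/d_0)$.

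Fix a unit vector $e$. Equation \eqref{eq:MA} gives
\[
 \Delta w=n-x\cdot\nabla w,\qquad \Delta w_e=-\xi\cdot e,\qquad
 \Delta w_{ee}=w_{ee}+\tr\big((\tau D^2w_e)^2\big).
\]
Consider a maximum point of $\log(-w)+\log w_{ee}+w_e^2/(2b^2)$ in $\{w<0\}$. Choose a basis with first vector $e$ in which $D^2w$ is diagonal at that point. There $w_j/w=-w_{11j}/w_{11}$ for $j>1$, so
\[
 \Delta\log w_{11}\ge\sum_{j>1}\frac{w_{11j}^2}{w_{jj}w_{11}^2}=\sum_{j>1}\frac{w_j^2}{w_{jj}w^2}.
\]
These terms cancel the corresponding terms of $\Delta\log(-w)$, leaving
\[
 0\ge-\frac{n+Rb}{|w|}-\frac{b^2}{w_{11}w^2}+\frac{w_{11}-nb}{b^2}.
\]
Since $|w|\le1$, this implies $|w|w_{11}\lesssim b^3$ at the maximum point. Comparison with the value at $x_0$ gives $d_0u_{ee}(x_0)\lesssim b^3$.
\end{proof}

\subsection{The second variation}

For $v=\sum_i\gamma_i\ell_i\log\ell_i+v_0$ with $v_0\in C^\infty(C)$, define
\[
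 H=D_x^2v,\quad P=\tau H,\quad T_{alk}=\partial_{z_l}P_{ak},\quad
 V_a=(x_k-\partial_{z_k})P_{ak},\quad \Theta_{al}=(x_k-\partial_{z_k})T_{alk}.
\]
Since $P=\sum_i\gamma_iY_i\otimes p_i+\tau D^2v_0$, the fields $P,T,V,\Theta$ are smooth on $C$. Since $P_{ak}=\partial_{z_a}v_{x_k}$, both $T$ and $\Theta$ are symmetric in $a,l$. It follows that
\begin{equation}\label{eq:V}
 V=Px-\tau\nabla\tr P=-\tau\nabla(\Delta+1)v,\qquad D_xV=P+\Theta M.
\end{equation}
For $j\ne i$, the symmetry of $\tau$ gives $\ell_j\,p_i\cdot Y_j=\ell_i\,p_j\cdot Y_i$, so $p_i\cdot Y_j=0$ on $F_i$. Hence \eqref{eq:bdry}, \eqref{eq:zform} and \eqref{eq:div} give
\begin{equation}\label{eq:Pbdry}
 P^Tp_i=\gamma_ip_i\quad\text{and}\quad p_i\cdot V=\gamma_i\quad\text{on }F_i,\qquad \E V=0.
\end{equation}
Put
\[
 \cD=M_{ab}M_{lm}\tau_{kj}T_{alk}T_{bmj}+\tr\big((\Theta M)^2\big).
\]
This quantity is invariant under linear changes of $x$, with the dual change of $z$. At a point where $\tau=I$ it equals $|T|^2+|\Theta|^2$.

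\begin{lemma}\label{lem:second}
There is a choice of $v_0$ for which $\E\cD\le2Q(\gamma)$.
\end{lemma}

\begin{proof}
When $\gamma=0$, two integrations by parts give
\[
 \E[v_0\Delta(\Delta+1)v_0]=\E[\nabla v_0\cdot V]=\E\tr\big((\tau D^2v_0)^2\big).
\]
So the kernel of $\Delta(\Delta+1)$ is the space of affine functions. By \eqref{eq:V}, for any $\gamma$ we can therefore choose $v_0$ so that $\diver_\mu V=\zeta\cdot x+\text{const}$ for some vector $\zeta$.

By \eqref{eq:Pbdry}, $\gamma_i-p_i\cdot V$ is $\ell_i$ times a smooth function. For $s$ near zero, $x\mapsto x+sV(x)$ is thus a diffeomorphism of $C$ onto $C^s=\{x:p_i\cdot x\le1+s\gamma_i\text{ for all }i\}$. Changing variables and using $\E V=0$, we see that $\log\int_{C^s}e^{-(\xi+s\zeta)\cdot x}\,dx$ has second derivative $-\E\tr((D_xV)^2)$ at zero. This function is at least $\cP(C^s)$, with equality at $s=0$. Replacing $1+s\gamma_i$ by $e^{s\gamma_i}$ adds $\int\gamma^2\,d\sigma$ to the second derivative of $\cP$. Hence
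\begin{equation}\label{eq:Qlower}
 Q(\gamma)\ge\E\tr\big((D_xV)^2\big)-\int\gamma^2\,d\sigma.
\end{equation}

Let $G=H\tau H$, and consider the fields
\[
 X_k=H_{al}T_{alk}=P_{ma}\partial_{x_m}P_{ak},\qquad
 Z_k=G_{aj}\varphi_{ajk}=(P^2)_{mj}\partial_{x_m}\tau_{jk}.
\]
The second expressions show that they are smooth on $C$. On $F_i$ we have $p_i\cdot\tau X=0$ and $p_i\cdot Z=-p_i\cdot P^2Y_i=-\gamma_i^2$. By \eqref{eq:div}, the right side of \eqref{eq:Qlower} is the expectation of
\[
 \mathcal I=\tr\big((D_xV)^2\big)+\diver_\mu(2\tau X+Z).
\]
It suffices to prove that $\mathcal I\ge\cD/2$ at each interior point.

Make a constant linear change of coordinates so that $\tau=I$ at the point. Put $S=D_x^3v$ and $J_{alk}=\varphi_{alm}H_{mk}$, so that $T=S+J$ there. A prime denotes interchange of the last two indices. By \eqref{eq:zform},
\[
 \tr(P\Theta M)+\diver_\mu(\tau X)=(\partial_{z_k}H_{al})T_{alk}=\langle S,T\rangle.
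\]
Contracting \eqref{eq:Dtau} with $G$ gives
\[
 \tr(P^2)+\diver_\mu Z=(\partial_{z_k}G_{aj})\varphi_{ajk}+G_{aj}\varphi_{alm}\varphi_{jlm}
 =2\langle S,J\rangle+\langle J,J'\rangle+|J|^2.
\]
Insert these in $\mathcal I$, using $D_xV=P+\Theta M$ and the full symmetry of $S$. The result is
\[
 \mathcal I=|\Theta|^2+|T|^2+\langle T,T'\rangle=|\Theta|^2+\tfrac12|T|^2+\tfrac32|\Sym T|^2,
\]
where $\Sym$ is full symmetrization. This proves the lemma.
\end{proof}

By continuity, $Q\ge0$ for every simple polytope, rational or not. Now consider a family of polytopes
\begin{equation}\label{eq:family}
 C_s=\{x:\theta_i\cdot x\le e^{a_i+s\gamma_i}\text{ for all }i\},\qquad0\le s\le1,
\end{equation}
with finitely many distinct unit vectors $\theta_i$. Any $n+1$ of these vectors satisfy a nontrivial relation $\sum c_i\theta_i=0$. The corresponding hyperplanes can share a point only if $\sum c_ie^{a_i+s\gamma_i}=0$, and for generic $(a_i)$ this happens for finitely many $s$. For all other $s$ the polytope $C_s$ is simple, and each constraint defines a facet or is strictly redundant. Thus $\frac{d^2}{ds^2}\cP(C_s)\le0$ off a finite set. Since $\frac{d}{ds}\cP(C_s)=\int\gamma\,d\sigma_{C_s}$ is continuous, $\cP(C_s)$ is concave. Approximating Wulff bodies by such families recovers the concavity of $\cH$.

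\subsection{Facet normals as approximate eigenvectors}

\begin{lemma}\label{lem:local}
Let $C$ be a simple polytope with $B\subset C\subset RB$ and $R\lesssim1$. Put
\[
 N=\int p\otimes p\,d\sigma,\qquad A=\Big(\int\gamma\,p\otimes p\,d\sigma\Big)N^{-1}.
\]
Then $\|N\|,\|N^{-1}\|\lesssim1$, and
\[
 \int|Ap-\gamma p|\,d\sigma\lesssim\sqrt{Q(\gamma)}.
\]
\end{lemma}

\begin{proof}
The bounds on $N$ follow from Lemma~\ref{lem:basic}. Both sides of the last inequality are continuous in the $p_i$, so we may assume that these are rational. Take the fields given by Lemma~\ref{lem:second}. For $y$ in the relative interior of a facet and $r\in[1-2\kappa,1)$, put $b(r)=\log(2/(1-r))$, and let $m(r,y)$ be the trace of the quadratic form $M(ry)$ on $p^\perp$.

We first show that
\begin{equation}\label{eq:tangential}
 \int m(r,y)\,d\sigma(y)\lesssim b(r).
\end{equation}
Let $\Lambda=\max_{rC}|\nabla u|\lesssim b(r)$ and $Y(y)=\nabla u(ry)-\Lambda y$. On each facet, the tangential divergence of $e^{-\xi\cdot y}Y$ equals $e^{-\xi\cdot y}(rm+O(\Lambda))$. Apply the divergence theorem on all facets and sum. Each $(n-2)$-face contributes $\int e^{-\xi\cdot y}\,Y\cdot\omega$, where $\omega$ is the sum of the outer unit conormals of the two adjacent facets. The vector $\omega$ is a positive multiple of the sum of their unit normals. So $y\cdot\omega=h_C(\omega)\ge|\omega|$ on that face, and $Y\cdot\omega\le0$. Since $m\ge0$ and $1\le h_C(\nu)\le R$, this proves \eqref{eq:tangential}.

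Cauchy--Schwarz, in coordinates where $\tau=I$, gives for arbitrary vectors $q,w,e$
\begin{equation}\label{eq:CS}
\begin{gathered}
 |q\cdot(\partial_wP)e|^2\le\tau(q,q)M(w,w)M(e,e)\,\cD,\\
 |q\cdot\Theta Mw|^2\le\tau(q,q)M(w,w)\,\cD,\qquad
 |q\cdot(Px-V)|^2\le n\,\tau(q,q)\,\cD.
\end{gathered}
\end{equation}
Here $\partial_w$ is a directional derivative in $x$. At $x=ry$, Lemma~\ref{lem:hessian} gives $\tau(p,p)\le1-r$ and $\tau(p,p)M(y,y)\lesssim b(r)^3$. Set
\[
 \mathcal R(y)=\int_{1-2\kappa}^1\sqrt{b(r)^3\,(1+m(r,y))\,\cD(ry)}\,dr.
\]
By Cauchy--Schwarz, \eqref{eq:tangential} and Lemma~\ref{lem:basic},
\[
 \int\mathcal R\,d\sigma\lesssim\Big(\int_0^1b(r)^4\,dr\Big)^{1/2}(\E\cD)^{1/2}\lesssim\sqrt{Q(\gamma)}.
\]

If $e\perp p$ is a unit vector, then $p\cdot P(y)e=0$ by \eqref{eq:Pbdry}. Integrating \eqref{eq:CS} along the ray gives $|p\cdot P(ry)e|\lesssim\mathcal R(y)$. In the radial direction, \eqref{eq:V} gives
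\[
 \frac d{dr}\,\frac{p\cdot V(ry)}r=\frac{p\cdot\Theta My}r+\frac{p\cdot(Px-V)}{r^2},
\]
and $p\cdot V(y)=\gamma$. Hence $|p\cdot V(ry)/r-\gamma|\lesssim\mathcal R(y)$. By the last bound in \eqref{eq:CS}, $p\cdot V(ry)/r$ differs from $p\cdot P(ry)y$ by $O(\sqrt{\cD(ry)})$. Every unit vector is a combination of $y$ and a unit vector in $p^\perp$ with coefficients $O(1)$. Therefore
\begin{equation}\label{eq:ray}
 |P(ry)^Tp-\gamma p|\lesssim\mathcal R(y)+\sqrt{\cD(ry)}.
\end{equation}

On $(1-\kappa)C$ we have $\|\tau\|,\|M\|\lesssim1$, so $|D_xP|^2\lesssim\cD$. The Poincar\'e inequality gives a constant matrix $A_0$ with $\int_{(1-\kappa)C}\|P^T-A_0\|^2\,d\mu\lesssim Q(\gamma)$. Averaging \eqref{eq:ray} over $1-2\kappa\le r\le1-\kappa$ and integrating in $y$, we obtain $\int|A_0p-\gamma p|\,d\sigma\lesssim\sqrt{Q(\gamma)}$. Finally, $(A_0-A)N=\int(A_0p-\gamma p)\otimes p\,d\sigma$, so $\|A_0-A\|\lesssim\sqrt{Q(\gamma)}$.
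\end{proof}

\subsection{Passage to an endpoint}

In the next lemma no bound on $A$ or $\gamma$ is assumed. The \emph{$\eta$-clusters} of a symmetric matrix are the groups obtained by cutting its ordered spectrum at every gap larger than $\eta$. Each has diameter at most $n\eta$.

\begin{lemma}\label{lem:endpoint}
Let $C$ be a polytope with $B\subset C\subset RB$ and $R\lesssim1$, and let $\gamma$ be constant on its facets. Let $A$ be diagonal with nondecreasing entries, and put $\rho=|Ap-\gamma p|$. Suppose that $K$ is centered, $\eps$ is small, and
\[
 h_K(p)\le e^\gamma,\qquad
 \int\rho\,d\sigma+|\tr A|+\big|\log|K|-\cP(C)\big|\lesssim\sqrt\eps.
\]
Then there are an upper triangular matrix $U$ and a function $\beta\ge0$ on $\partial C$, with
\[
 \|U-I\|\lesssim\eps^{1/4},\qquad\int\beta^2\,d\sigma\lesssim\sqrt\eps,
\]
such that $\widehat K=e^{-A}U^{-1}K$ is round and $\widehat p=e^{-\gamma}e^AU^Tp$ satisfies
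\begin{equation}\label{eq:endpoint}
 h_{\widehat K}(\widehat p)\le1,\qquad|\widehat p-p|\lesssim\rho+\beta.
\end{equation}
If $A$ has only one $(1/n)$-cluster, then $U=I$ and $\beta=0$.
\end{lemma}

\begin{proof}
The first inequality in \eqref{eq:endpoint} holds for any invertible $U$. Let $E_1,\ldots,E_r$ be the coordinate subspaces belonging to the $(1/n)$-clusters, in increasing order, and let $\lambda_i$ be the least eigenvalue on $E_i$. In this proof $x_i$ is the component of a vector $x$ in $E_i$, and $E_{\le i}$, $x_{>i}$ and similar symbols denote the corresponding sums.

Say that a boundary point has \emph{type $i$} if $\rho\le1$ there and $\gamma$ is within $1/(3n)$ of an eigenvalue in the $i$th cluster. At such a point,
\begin{equation}\label{eq:type}
 |\gamma-\lambda_i|\le2,\qquad|p-p_i|\lesssim\rho,\qquad|e^{A-\gamma}p_i-p_i|\lesssim\rho.
\end{equation}
At points with no type, $\rho\gtrsim1$, because $|p|\ge1/R$.

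We begin by bounding sections of $K$. Let $x\in K\cap E_{\le i}$. At points of type at most $i$ we have $|p\cdot x|\le ne^\gamma\lesssim e^{\lambda_i}$. At all other points $|p\cdot x|\lesssim\rho|x|$. By \eqref{eq:span}, $|x|\lesssim e^{\lambda_i}+\sqrt\eps\,|x|$, so
\begin{equation}\label{eq:section}
 |x|\lesssim e^{\lambda_i}\qquad(x\in K\cap E_{\le i}).
\end{equation}

Orthogonalize the flag with respect to the inner product $\Sigma_K^{-1}$. This gives a matrix $U$ with $(U-I)E_i\subset E_{<i}$ for which the spaces $UE_i$ are $\Sigma_K^{-1}$-orthogonal. In particular $\det U=1$, so $\log|\widehat K|=\cP(C)+O(\sqrt\eps)$. If $X$ is uniform on $\widehat K$, its components $X_i$ are centered and uncorrelated. By \eqref{eq:kls}, the $\Sigma_K^{-1}$-orthogonal projection onto $UE_j$ maps $K$ into $(n+1)K\cap E_{\le j}$. Thus \eqref{eq:section} gives
\begin{equation}\label{eq:blocks}
 |Ue^Ax_j|\lesssim e^{\lambda_j}\qquad(x\in\widehat K).
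\end{equation}
Taking the $E_j$-component shows that $|x|\lesssim1$ on $\widehat K$. Now $\widehat p\cdot x_j=e^{-\gamma}p\cdot Ue^Ax_j$. At a point of type $i$, apply \eqref{eq:type} and \eqref{eq:blocks} to the terms with $j\le i$. This gives
\begin{equation}\label{eq:expand}
 \widehat p\cdot x=p_i\cdot x_i+\widehat p\cdot x_{>i}+O(\rho)\qquad(x\in\widehat K).
\end{equation}
Define $\beta=\max_{x\in\widehat K}|\widehat p\cdot x_{>i}|$ at points of type $i$, and $\beta=0$ at points with no type. Since $|\widehat p\cdot x|\le n$ on $\widehat K$, we have $\beta\lesssim1$.

We estimate $\beta$ by entropy. Write $\mathbf E$ for expectation with respect to $X$, and put $m_i=\mathbf E[X_i\mid X_{>i}]$. Let $D_i\subset E_i$ be the support of the conditional law of $X_i-m_i$ given $X_{>i}$. Almost surely $D_i$ is a convex body in $E_i$ with the origin in its relative interior. By Jensen's inequality, a centered density on $D_i$ has entropy at most $\log\int_{D_i}e^{-\zeta\cdot x}\,dx$ for every $\zeta\in E_i$, hence at most $\cP(D_i)$. For the random body $D=\bigoplus_iD_i$, the chain rule for entropy and \eqref{eq:tangent} give
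\begin{equation}\label{eq:entropy}
 \log|\widehat K|\le\mathbf E\,\cP(D)\le\cP(C)+\int\mathbf E\log h_D(p)\,d\sigma.
\end{equation}
The body $D$ lies in a ball of radius $O(1)$. At points with no type, therefore, $\log h_D(p)\lesssim\rho$. At a point of type $i$, \eqref{eq:type} and \eqref{eq:expand} give
\[
 h_D(p)\le1+\rho'-F,\qquad F=p_i\cdot m_i+\widehat p\cdot X_{>i},
\]
with a nonrandom $0\le\rho'\lesssim\rho$. Here $\mathbf EF=0$ and $|F|\lesssim1$. For $-1<s\lesssim1$ one has $\log(1+s)\le s-n^{-c}s^2$ with an absolute $c$. Hence
\[
 \mathbf E\log h_D(p)\le\rho'-n^{-c}\,\mathbf EF^2.
\]
Since $X_i$ is uncorrelated with $X_{>i}$, so is $m_i$. By \eqref{eq:kls},
\[
 \mathbf EF^2\ge\mathbf E(\widehat p\cdot X_{>i})^2\ge\beta^2/(n+1)^2.
\]
Substitution in \eqref{eq:entropy} proves $\int\beta^2\,d\sigma\lesssim\sqrt\eps$. In particular, $\int\beta\,d\sigma\lesssim\eps^{1/4}$.

At points with a type, \eqref{eq:expand} now gives $|(\widehat p-p)\cdot x|\lesssim\rho+\beta$ for $x\in\widehat K$. Consequently $h_{\widehat K}(p)\le1+O(\rho+\beta)$, and this is trivially true at the other points. By \eqref{eq:tangent},
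\[
 \cP\big(\conv(\widehat K\cup C)\big)\le\log|\widehat K|+O(\eps^{1/4}).
\]
Lemma~\ref{lem:fill} shows that $C$ lies in a dilate of $\widehat K$ by a factor $O(1)$. So $\widehat K$ is round. This proves \eqref{eq:endpoint} at points with a type. At the others it holds because $|\widehat p|\lesssim1\lesssim\rho$.

It remains to estimate $U$. Roundness and \eqref{eq:blocks} give $\|U\|\lesssim1$. Consider a point of type $i$. Since $(U^T-I)p_i\in E_{>i}$, the component of $(U^T-I)p$ in $E_{\le i}$ is $O(\rho)$. Its component in $E_{>i}$ is $e^{\gamma-A}\widehat p_{>i}-p_{>i}$, which is $O(\rho+\beta)$ because $A\succeq\gamma I$ on $E_{>i}$. Thus $|(U^T-I)p|\lesssim\rho+\beta$, and again this is trivial at points with no type. Now \eqref{eq:span} gives $\|U-I\|\lesssim\eps^{1/4}$.
\end{proof}

\subsection{Construction of the extremal pair}\label{subsec:final}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
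Let $\eps>0$ satisfy $\delta_t(K,L)\le\eps$. We show that $\alpha(K,L)\lesssim\eps^{1/4}$. Since $\alpha\le2$, we may assume that $\eps$ is small. Both $\alpha$ and $\delta_t$ are invariant under separate dilations and under a common linear map, so we first take $|K|=|L|=1$.

Put $W_s=W[h_K^{1-s}h_L^s]$ and $\Phi(s)=\cP(W_s)$. The function $\Phi$ is concave and vanishes at $0$ and $1$. It satisfies $\Phi(t)\le t(1-t)\eps$ if $t>0$, and $\Phi'(0)\le\eps$ if $t=0$. In either case $0\le\Phi\le\eps$. Moreover $-W_s\subset nW_s$, because $-K\subset nK$ and $-L\subset nL$.

Choose a generic family \eqref{eq:family} with $a_i\ge\log h_K(\theta_i)$ and $a_i+\gamma_i\ge\log h_L(\theta_i)$. If the directions are dense enough and these inequalities are close enough to equalities, then $W_s\subset C_s\subset e^{\eps/n}W_s$ for all $s\in[0,1]$. The concave function $\cP(C_s)$ takes values in $[0,2\eps]$, so its derivative has absolute value at most $6\eps$ on $[1/3,2/3]$. Fix a nonexceptional $s$ in this interval at which its second derivative is at least $-40\eps$, and put $C=C_s$.

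Since $-C\subset2nC$, John's theorem for $C\cap(-C)$ gives a linear position in which Lemma~\ref{lem:local} applies. The further change $x\mapsto N^{1/2}x$ replaces $p$ by $N^{-1/2}p$ and $A$ by the symmetric matrix $N^{-1/2}AN^{1/2}$. After a rotation and a dilation, $A$ is diagonal with nondecreasing entries, and $B\subset C\subset RB$ with $R\lesssim1$. Apply the same maps to $K$ and $L$. With $\rho=|Ap-\gamma p|$, we have
\begin{equation}\label{eq:data}
\begin{gathered}
 h_K(p)\le e^{-s\gamma},\qquad h_L(p)\le e^{(1-s)\gamma},\qquad
 \log|K|=\log|L|=\cP(C)+O(\eps),\\
 \int\gamma\,d\sigma=O(\eps),\qquad\int\rho\,d\sigma\lesssim\sqrt\eps,\qquad
 \tr A=\int y\cdot Ap\,d\sigma=O(\sqrt\eps).
\end{gathered}
\end{equation}

Apply Lemma~\ref{lem:endpoint} to $L$ with $(1-s)\gamma$ and $(1-s)A$. Apply it to $K$ with $-s\gamma$ and $-sA$, reversing the order of the coordinates. We obtain an upper triangular $U_L$, a lower triangular $U_K$, and round bodies $\widehat K,\widehat L$ with
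\[
 K=U_Ke^{-sA}\widehat K,\qquad L=U_Le^{(1-s)A}\widehat L.
\]
Let $\beta$ be the sum of the two functions supplied by the lemma.

We next pass to a common basis. Write $U_L^{-1}U_K=I+S$, so that $\|S\|\lesssim\eps^{1/4}$. There is a factorization $I+S=U_-U_+$, with $U_-$ lower triangular, $U_+$ upper triangular and $\|U_\pm-I\|\lesssim\eps^{1/4}$. Indeed, let $Y_-$ be the strictly lower triangular part of a matrix $Y$, and let $Y_+=Y-Y_-$. The map $Y\mapsto S-Y_-Y_+$ is a contraction of the Hilbert--Schmidt ball of radius $2\|S\|_{\rm HS}$, and its fixed point gives $U_\pm=I+Y_\pm$. Put $U=U_LU_-=U_KU_+^{-1}$.

Let $\eta\ge\eps^{1/4}$ be small. Let $\Pi_j$ be the spectral projections of the $\eta$-clusters of $A$. Obtain $\bar A$ from $A$ by replacing each eigenvalue by the least one in its cluster, and set
\[
 T_K=Ue^{-s\bar A},\quad T_L=Ue^{(1-s)\bar A},\qquad
 \widetilde K=T_K^{-1}K,\quad\widetilde L=T_L^{-1}L.
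\]
Then
\[
 \widetilde K=e^{s(\bar A-A)}\big(e^{sA}U_+e^{-sA}\big)\widehat K,\qquad
 \widetilde L=e^{(1-s)(A-\bar A)}\big(e^{-(1-s)A}U_-^{-1}e^{(1-s)A}\big)\widehat L.
\]
By triangularity, each conjugation multiplies the nonzero entries by factors at most one, and fixes the diagonal. So both matrices acting here are $I+O(\eta)$, however large $A$ is. Thus $\widetilde K$ and $\widetilde L$ are round, and their logarithmic volumes are $\cP(C)+O(\eta)$. By \eqref{eq:endpoint}, the vectors $p_K=e^{s\gamma}T_K^Tp$ and $p_L=e^{-(1-s)\gamma}T_L^Tp$ satisfy
\begin{equation}\label{eq:pKL}
 h_{\widetilde K}(p_K)\le1,\qquad h_{\widetilde L}(p_L)\le1,\qquad
 |p_K-p|+|p_L-p|\lesssim\eta+\rho+\beta.
\end{equation}

Define
\[
 D=\bigoplus_j\Pi_j\conv(\widetilde K\cup\widetilde L),\qquad D_0=D-g(D).
\]
The body $D$ is round and contains $\widetilde K$ and $\widetilde L$. The summands of $D_0$ are centered, and $\bar A$ is scalar on each of them. Hence $(T_KD_0,T_LD_0)$ is an extremal pair.

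At a point of $\partial C$, let $j$ index the cluster nearest to $\gamma$. All eigenvalues outside this cluster are at distance at least $\eta/2$ from $\gamma$, so $|p-\Pi_jp|\le2\rho/\eta$. On the range of $\Pi_j$ we have $h_D=\max(h_{\widetilde K},h_{\widetilde L})$. With \eqref{eq:pKL}, this gives
\begin{equation}\label{eq:hD}
 \max\{h_D(p),h_D(p_K),h_D(p_L)\}\le1+O(\eta+\rho/\eta+\beta).
\end{equation}
Take $\eta=\eps^{1/4}$. Then \eqref{eq:tangent} yields $\cP(D)\le\cP(C)+O(\eps^{1/4})$. By Lemma~\ref{lem:fill},
\[
 |\widetilde K\triangle D_0|\lesssim\eps^{1/4}|\widetilde K|,\qquad
 |\widetilde L\triangle D_0|\lesssim\eps^{1/4}|\widetilde L|.
\]
Applying $T_K$ and $T_L$ completes the proof.
\end{proof}

\section{Proof of Theorem 1.2}\label{sec:sharp}

In this section $n$ is fixed, $\theta\downarrow0$, and implied constants may depend on $n$.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
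Write $x=(x',x'')\in\R^k\times\R^{n-k}$, where $k=1$ if $n=2$ and $k=2$ otherwise. Let $\Pi$ be the projection onto the first factor. We define centered polytopes $P_{\theta,b}$ and take $K=P_{\theta,1}$ and $L=P_{\theta,e^\theta}$. The body $W[h_K^{1-t}h_L^t]$ is contained in the polytope with the same facet normals and geometrically interpolated support numbers. Let $\psi(t)$ be the logarithm of the volume of that polytope. To obtain $\delta_t=O(\theta^4)$ uniformly in $t$, it suffices to show that $\psi''=O(\theta^4)$.

For $n\ge3$, choose unit vectors $v_1,v_2,v_3\in\R^2$ with sum zero, and put
\[
 P_{\theta,b}=\{x:|x''|_\infty\le1,\ |v_j\cdot x'-\theta x_n|\le b\text{ for }j=1,2,3\}.
\]
This polytope is origin-symmetric. Its section at height $x''$ is a hexagon with area proportional to $b^2-3\theta^2x_n^2$, so its volume is proportional to $b^2-\theta^2$. Up to an affine function, $\psi(t)=\log(1-\theta^2e^{-2t\theta})$. Hence $\psi''=O(\theta^4)$.

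For $n=2$, put $v_1=1$, $v_2=-1$, and
\[
 P_{\theta,b}=\{x:|x_2|\le1,\ |x_1|\le b+\theta x_2\}-\frac\theta{3b}e_2.
\]
This trapezoid is centered. Its support values at $\pm e_2$ are $h_\pm=1\mp\theta/(3b)$, and at $(\pm1,-\theta)$ they equal $h_0=b+\theta^2/(3b)$. The area of a trapezoid with such support values is
\[
 2h_0\,(h_++h_-)\Big(1+\frac{\theta(h_+-h_-)}{2h_0}\Big).
\]
Along the interpolation, $\log h_\pm$ are affine with slopes $O(\theta^2)$, $\log h_0$ is affine with slope $O(\theta)$, and $h_+-h_-=O(\theta)$. Again $\psi''=O(\theta^4)$.

We turn to the lower bound. In both cases $L=e^{\theta\Pi}P_{\theta e^{-\theta},1}$. The covariance of $P_{\theta,1}$ is smooth in $\theta$ and commutes with $\Pi$ at $\theta=0$. Therefore
\[
 \Sigma_L\Sigma_K^{-1}=I+2\theta\Pi+O(\theta^2).
\]
Suppose that, along a sequence $\theta\downarrow0$, there are extremal pairs with $|K\triangle K'|+|L\triangle L'|=o(\theta)$. Then $K'$ and $L'$ converge to $P_{0,1}$ in the Hausdorff metric, and
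\[
 (\Sigma_{L'}\Sigma_{K'}^{-1}-I)/(2\theta)\longrightarrow\Pi.
\]
For an extremal pair, $\Sigma_{L'}\Sigma_{K'}^{-1}=\sum_ia_i^2\pi_i$, where the $\pi_i$ are the projections onto the summands. Let $\Pi'$ be the sum of those $\pi_i$ with $a_i^2>1+\theta$. By continuity of spectral projections, $\Pi'\to\Pi$. Also $K'=\Pi'K'\oplus(I-\Pi')K'$.

Put $e=\frac14(I-\Pi')e_n=\frac14e_n+o(1)$ and $\Omega=\{|x'|\le2,\ |x''|_\infty\le\frac12\}$. For small $\theta$ and $x\in\Omega$, both $(I-\Pi')x$ and $(I-\Pi')(x+e)$ lie in $(I-\Pi')K'$. Thus $x\in K'$ if and only if $x+e\in K'$, and
\begin{equation}\label{eq:shift}
 \int_\Omega|\mathbf 1_K(x+e)-\mathbf 1_K(x)|\,dx\le2|K\triangle K'|=o(\theta).
\end{equation}
On the other hand, the facet normals $q_j=(v_j,0)-\theta e_n$ of $K$ have mean $-\theta e_n$, so $|q_j\cdot e|\ge\theta/5$ for some $j$. For $x$ in a fixed neighborhood of $(v_j,0)$, membership of $x$ and of $x+e$ in $K$ is decided by this one facet. The integral in \eqref{eq:shift} is therefore at least a constant multiple of $\theta$, a contradiction.
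\end{proof}

\section{Proofs of Theorems 1.3 and 1.4}\label{sec:rest}

Both proofs use the notation of Section~\ref{subsec:final}.

\begin{proof}[Proof of Theorem~\ref{thm:quadratic}]
Let $\eps>0$ satisfy $\delta_t(K,L)\le\eps$, and write $\iota=\iota(K)\le1$. We may assume that $\eps^{1/4}/\iota$ is small, since otherwise $\iota^2\lesssim\sqrt\eps$ and there is nothing to prove.

Let $\omega$ be the largest gap between consecutive eigenvalues of $A$. If $\omega>0$, let $\Pi_-$ and $\Pi_+$ be the spectral projections on the two sides of that gap, and put $D'=\Pi_-\widehat K\oplus\Pi_+\widehat K$. As in \eqref{eq:hD}, the bounds \eqref{eq:endpoint} give $h_{D'}(p)\le1+O(\rho/\omega+\rho+\beta)$. Since $\iota(\widehat K)=\iota$, formula \eqref{eq:tangent} and Lemma~\ref{lem:fill} imply
\[
 \iota\lesssim\sqrt\eps/\omega+\eps^{1/4}.
\]
(If the right side is not small, this bound is trivial.) The last term can be absorbed, so $\omega\lesssim\sqrt\eps/\iota$. By the trace bound in \eqref{eq:data}, $\|A\|\lesssim\sqrt\eps/\iota$, which is small.

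Thus there is only one cluster in Lemma~\ref{lem:endpoint}, so $U_K=U_L=I$ and $\beta=0$. By \eqref{eq:endpoint}, both $h_K(p)$ and $h_L(p)$ are at most $1+O(\|A\|+\rho)$. Hence
\[
 \cP(\conv(K\cup L))\le\log|K|+O(\sqrt\eps/\iota).
\]
Lemma~\ref{lem:fill}, applied to $K$ and to $L$, gives $|K\triangle L|\lesssim|K|\sqrt\eps/\iota\le|K|\sqrt\eps/\iota^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inclusion}]
Put $\eta=\eps^{1/(2n+2)}$. If $\eta$ is not small, choose a basis in which $\Sigma_K$ and $\Sigma_L$ are both diagonal. By \eqref{eq:kls}, $K$ and $L$ are within a factor $O(1)$ of two centered coordinate boxes, and these form an extremal pair.

If $\eta$ is small, use it in the construction of Section~\ref{subsec:final}. Since $\beta\le\eta+\beta^2/\eta$, the bounds \eqref{eq:pKL} and \eqref{eq:hD} show that, for a suitable absolute $c$, the body
\[
 K^+=\conv\big(\widetilde K\cup(1+n^c\eta)^{-1}D\big)
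\]
satisfies $h_{K^+}(p_K)\le1+O((\rho+\beta^2)/\eta)$. Now $h_{T_KK^+}(p)=e^{-s\gamma}h_{K^+}(p_K)$. Hence \eqref{eq:tangent} and \eqref{eq:data} give
\[
 \cP(T_KK^+)\le\log|K|+O(\sqrt\eps/\eta)=\log|K|+O(\eta^n).
\]
By Lemma~\ref{lem:fill}, $K^+\subset(1+O(\eta))\widetilde K$. Therefore $\widetilde K\subset D\subset(1+O(\eta))\widetilde K$, and the same argument applies to $\widetilde L$. In particular $|g(D)|\lesssim\eta$. For a suitable $\eta'\lesssim\eta$, the extremal pair $K'=(1-\eta')T_KD_0$, $L'=(1-\eta')T_LD_0$ satisfies the required inclusions.
\end{proof}

\end{document}
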